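\documentclass[centertags,12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{Hidden symmetries and varieties of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\remarks}{\medskip\noindent{\bf Remarks. }}
\renewcommand{\qedsymbol}{$\diamond$}

\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\HH{\mathbf{H}}
\newcommand\hX{\widehat{X}}
\newcommand\hU{\widehat{U}}
\newcommand\hY{\widehat{Y}}
\newcommand\hF{\widehat{F}}
\newcommand\tX{\widetilde{X}}
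\newcommand\oX{\overline{X}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fp{\mathfrak{p}}
\newcommand\bs{\backslash}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a smooth, connected, complex quasi-projective variety of
dimension $n$; this is what ``variety'' will mean below. Write
$X=\oX\setminus B$, with $\oX$ smooth and projective and $B$ a simple
normal crossing divisor. Recall that $X$ is of {\em log general type}
if the volume
$$\vol(X):=\limsup_{m\to\infty}\frac{n!}{m^n}\,\dim H^0(\oX,m(K_{\oX}+B))$$
is positive. Examples include projective varieties of general type,
quotients of bounded symmetric domains by torsion-free lattices
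({\em locally symmetric varieties}), and every sufficiently small
Zariski open subset of any variety.

Let $\hX\to X$ be a connected regular cover with deck group $\Gamma$,
for example the universal cover $\tX$. We ask how much larger than
$\Gamma$ the group $\Aut(\hX)$ of biholomorphisms of $\hX$ can be.
Finite extensions of $\Gamma$ are controlled by the following
consequence of theorems of Sakai \cite{Sa} and
Hacon--McKernan--Xu \cite{HMX}.

\begin{proposition}[Bounded symmetry]
\label{proposition:bounded}
For each $n$ there is a constant $c_n$ with the following property. If
$X$ is of log general type, and if $\Gamma'<\Aut(\hX)$ contains $\Gamma$
with finite index, then $[\Gamma':\Gamma]\leq c_n\vol(X)$.
\end{proposition}

We prove this in \S\ref{section:forms}, which also introduces the
pluricanonical forms used in the rest of the paper.

\bigskip
\noindent
{\bf Continuous symmetry. } The index $[\Aut(\tX):\pi_1(X)]$ is infinite
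when $X$ is locally symmetric. Kazhdan conjectured a converse: an
irreducible bounded domain which has a compact quotient and a
one-parameter group of automorphisms is symmetric. This was proved by
Nadel \cite{Na} and Frankel \cite{Fr}, in the following stronger form.
If $X$ is {\em compact} and $K_X$ is {\em ample}, then a finite cover of
$X$ is the product of a locally symmetric variety and a variety whose
universal cover has discrete automorphism group. Farb and Weinberger
\cite{FW2} gave another proof for aspherical $X$.

The problem of extending this theorem to noncompact quotients goes back
to \cite{Fr}. The best results that we know of are those of Liu and Wu
\cite{LW}. They prove that a bounded pseudoconvex domain with a quotient
of finite K\"ahler--Einstein volume has semisimple $\Aut^0$. They obtain a
symmetric domain under further hypotheses, which include contractibility
and a uniform squeezing condition.

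Our main result solves the problem for quasi-projective quotients. It
needs no curvature, completeness or asphericity assumption.

\begin{theorem}[Splitting theorem]
\label{theorem:splitting}
Let $X$ be a variety of log general type, and let $\hX$ be a connected
regular cover of $X$ with deck group $\Gamma$. Then there are a
biholomorphism $\hX\cong D\times\hY$ and a finite index subgroup
$\Gamma_0\times\Gamma_1<\Gamma$, acting factorwise, such that:
\begin{enumerate}
\item $D$ is a bounded symmetric domain, and $\Gamma_0$ is a
torsion-free lattice in $\Aut^0(D)$;
\item $Y=\Gamma_1\bs\hY$ is a variety of log general type, and the
finite cover of $X$ given by $\Gamma_0\times\Gamma_1$ is isomorphic, as
a variety, to $(\Gamma_0\bs D)\times Y$;
\item $\Aut^0(D)\times\Gamma_1$ has finite index in $\Aut(\hX)$. In
particular $\Gamma_1$ has finite index in $\Aut(\hY)$.
\end{enumerate}
Either factor may be a point.
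\end{theorem}

\begin{corollary}[Kazhdan's conjecture, quasi-projective case]
\label{corollary:domain}
Let $\Omega\subset\C^n$ be a bounded domain which is a regular cover of
a quasi-projective variety. Then $\Omega$ is biholomorphic to the
product of a bounded symmetric domain and a complex manifold with
discrete automorphism group.
\end{corollary}

Call $X$ {\em irreducible} if no finite cover of $X$ is a product of two
varieties of positive dimension. Theorem \ref{theorem:splitting} and
Proposition \ref{proposition:bounded} immediately give the following.

\begin{corollary}[Symmetry gap]
\label{corollary:gap}
Let $X$ be an irreducible variety of log general type. If
$[\Aut(\tX):\pi_1(X)]>c_n\vol(X)$, then $X$ is locally symmetric.
\end{corollary}

\remarks
\begin{enumerate}
\item As far as we know, Theorem \ref{theorem:splitting} is new even for
projective $X$ when $K_X$ is big but not ample.

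\item We assume throughout that the quotient is algebraic. We make no
claim about quotients which are only known to have finite volume.

\item Corollary \ref{corollary:gap} is a holomorphic counterpart of
Conjecture 1.6 of \cite{FW2}, which concerns Riemannian metrics on
aspherical manifolds.
\end{enumerate}

\bigskip
\noindent
{\bf Hidden symmetries. } Farb and Weinberger \cite{FW1} showed that the
locally symmetric metric on a closed arithmetic manifold can be
recognized from the isometries of finite covers. Theorem
\ref{theorem:splitting} allows us to recognize arithmetic varieties in
the same way, with no assumption on $\pi_1(X)$. We use a slightly wider
notion than theirs.

\begin{definition}[Hidden symmetry]
A {\em hidden symmetry} of a variety $X$ is an isomorphism
$\phi:X_1\to X_2$ between two connected finite \'etale covers
$p_i:X_i\to X$. We identify two hidden symmetries if they define the same
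correspondence $p_2\phi p_1^{-1}$ on $X$. The {\em orbit} of $x\in X$ is
the union of the finite sets $p_2\phi p_1^{-1}(x)$.
\end{definition}

An {\em arithmetic variety} is a locally symmetric variety whose lattice
is arithmetic. Its Hecke correspondences are hidden symmetries. The idea
of characterizing such varieties by their correspondences is due to
Piatetski-Shapiro and Shafarevich \cite{PS}.

\begin{theorem}[Characterizing arithmetic varieties]
\label{theorem:arithmetic}
Let $X$ be a variety of log general type.
\begin{enumerate}
\item $X$ has infinitely many hidden symmetries if and only if some
finite cover of $X$ has a positive-dimensional arithmetic variety as a
direct factor.
\item Some point of $X$ has a Zariski dense orbit if and only if $X$ is
an arithmetic variety.
\end{enumerate}
\end{theorem}

For curves this is Margulis's commensurator criterion \cite{Ma}; see
\cite{SM} and \cite{Kr}. For compact $X$ with $K_X$ ample it follows from
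that criterion and \cite{Fr}. The hypotheses of (2) are purely algebraic,
so one also recovers Kazhdan's theorem \cite{Ka} that the conjugate of an
arithmetic variety by an automorphism of $\C$ is arithmetic.

Our proof is built around the method of \cite{FW1}. One closes up the
symmetries to a Lie group $G$, takes a harmonic map which a priori is
only $\Gamma$-equivariant, and uses uniqueness to show that it is
$G$-equivariant. The division into a semisimplicity step and a harmonic
map step follows \cite{Na} and \cite{Fr}, and the use of integration over
$\Gamma\bs G$ in the second step is Frankel's. Those papers rely on the
K\"ahler--Einstein metric of a compact manifold. We use instead the
translates of finitely many bounded pluricanonical forms. These produce
the Lie group, exclude its compact factors, and show that the harmonic
map has finite energy.

\section{Bounded forms and Proposition \ref{proposition:bounded}}
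\label{section:forms}

We will use three standard facts (see \cite{Ii}). The number $\vol(X)$
does not depend on $\oX$, and is multiplicative in finite \'etale covers.
A nonempty Zariski open subset of a variety of log general type is of log
general type. So is each component of the general fiber of a dominant
morphism from such a variety.

\subsection{Bounded pluricanonical forms}

Let $\Delta$ be the unit disk and $\HH$ the upper half-plane. Every
complex $n$-manifold $M$ carries the {\em Kobayashi--Eisenman}
pseudo-volume form $\Psi_M$. It is the largest pseudo-volume form whose
pullback by every holomorphic map $\Delta^n\to M$ is at most the
Poincar\'e volume form. We need the following properties (see \cite{Ko}).

\begin{itemize}
\item Holomorphic maps between $n$-manifolds do not increase $\Psi$, and
covering maps preserve it.

\item On a product of disks, half-planes and punctured disks, $\Psi$ is
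the Poincar\'e volume form. On $\C\times\Delta^{n-1}$ it is zero.

\item (Ahlfors--Schwarz) Let $v$ be a continuous pseudo-volume form.
Suppose that on $\{v>0\}$ it is smooth and satisfies $dd^c\log v>0$ and
$(dd^c\log v)^n\geq cv$, with $c>0$. Then $v\leq C\Psi_M$ for some $C$.
\end{itemize}

By the first two properties $\int_X\Psi_X<\infty$ for every variety $X$.
Moreover, where $B=\{z_1\cdots z_k=0\}$, the density of $\Psi_X$ is
$O(|z_1\cdots z_k|^{-2})$.

A holomorphic $m$-canonical form $s$ on $M$ gives a pseudo-volume form
$|s|^{2/m}$. We call $s$ {\em bounded} if $|s|^{2/m}\leq C\Psi_M$ for
some $C$. The estimate above shows that a bounded form on a variety
extends to a section of $m(K_{\oX}+B)$, and so is algebraic.

A {\em Poincar\'e-type metric} on $X$ is a complete K\"ahler metric
$$\omega_P=\omega_0-\sum_j dd^c\log(\log\|\sigma_j\|^2)^2.$$
Here $\omega_0$ is a K\"ahler form on $\oX$, and the $\sigma_j$ are
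sections defining the components of $B$, scaled to have small norm. The
form $\omega_P$ extends to a closed positive current on $\oX$.

The next two lemmas are essentially in \cite{CG} and \cite{Sa}. We
include the proofs because we need these exact statements.

\begin{lemma}
\label{lemma:forms}
Let $X$ be of log general type. For some $m$ there are nonzero bounded
$m$-canonical forms $s_0,\ldots,s_N$ on $X$ such that
$(s_1/s_0,\ldots,s_N/s_0)$ is a closed embedding of
$U_0:=\{x\in X:s_0(x)\neq0\}$ into $\C^N$.
\end{lemma}

\begin{proof}
Choose a very ample divisor $P$ with $P+B$ ample, and a smooth metric of
positive curvature on $P+B$. By Kodaira's lemma there is a nonzero
section $e$ of $l(K_{\oX}+B)-P-B$ for some $l>0$. The metric turns
$|e|^{2/l}$ into a pseudo-volume form $v_0$ on $X$, with density
$O(|z_1\cdots z_k|^{-2})$. Put
$$v=v_0\Big/\prod_j(\log\|\sigma_j\|^2)^2.$$
Away from the zeros of $e$, the form $dd^c\log v$ is a Poincar\'e-type
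metric, so its top power is at least $cv$ (see \cite{CG}). Hence
$v\leq C\Psi_X$.

Let $\sigma=\prod\sigma_j$. If $a$ is a section of $rP$, then
$s=(e\sigma)^ra$ is an $rl$-canonical form, and
$|s|^{2/rl}\leq C'\|\sigma\|^{2/l}v_0\leq C''v$. So $s$ is bounded. Take
$r$ so large that some nonzero section $a_0$ of $rP$ vanishes wherever
$e\sigma$ does. Extend $a_0$ to a basis $a_0,\ldots,a_N$ of the sections
of $rP$, and put $s_i=(e\sigma)^ra_i$. Then $U_0=\oX\setminus\{a_0=0\}$
and $s_i/s_0=a_i/a_0$.
\end{proof}

\begin{lemma}
\label{lemma:algebraic}
Let $V$ and $X$ be varieties of dimension $n$, with $X$ of log general
type. Every holomorphic map $\phi:V\to X$ whose Jacobian is not
identically zero is a morphism.
\end{lemma}

\begin{proof}
The forms $\phi^*s_i$ are bounded, hence algebraic, and $\phi^*s_0\neq0$.
So the functions $(s_i/s_0)\circ\phi$ are rational. Thus $\phi$ is both
rational and holomorphic, and so is a morphism.
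\end{proof}

\subsection{Proof of Proposition \ref{proposition:bounded}}

Let $\Gamma''<\Gamma$ be a finite index subgroup which is normal in
$\Gamma'$. The finite cover $V=\Gamma''\bs\hX$ is a variety of log general
type, with $\vol(V)=[\Gamma:\Gamma'']\vol(X)$. The finite group
$Q=\Gamma'/\Gamma''$ acts faithfully on $V$, and the action is algebraic
by Lemma \ref{lemma:algebraic}.

Choose a $Q$-equivariant normal crossing compactification
$(\overline{V},B_V)$, and let $\pi:\overline{V}\to W=Q\bs\overline{V}$ be
the quotient. Then $K_{\overline{V}}+B_V=\pi^*(K_W+B_W)$, where $(W,B_W)$
is a projective log canonical pair whose coefficients lie in
$\{1\}\cup\{1-1/k:k\geq1\}$. This set satisfies the descending chain
condition. By \cite[Theorem 1.3]{HMX}, there is a $\delta_n>0$ such that
every $n$-dimensional pair of this kind with $K_W+B_W$ big has
$\vol(K_W+B_W)\geq\delta_n$. Therefore
$$[\Gamma:\Gamma'']\vol(X)=|Q|\vol(K_W+B_W)\geq[\Gamma':\Gamma'']\,\delta_n,$$
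and we may take $c_n=1/\delta_n$. \qed

\section{Proof of the main results}

We prove Theorem \ref{theorem:splitting} in
\S\S\ref{subsection:closure}--\ref{subsection:splitting}. Write
$A=\Aut(\hX)$. We fix $s_0,\ldots,s_N$ and $U_0$ as in Lemma
\ref{lemma:forms}, and regard the $s_i$ as $\Gamma$-invariant forms on
$\hX$.

\subsection{Closing up the automorphism group}
\label{subsection:closure}

Let $\hU_0\subset\hX$ be the preimage of $U_0$, and put
$$\hU=A\cdot\hU_0,\qquad U=\Gamma\bs\hU.$$
The complement of $\hU$ is the common zero set of the forms $a^*s_0$,
$a\in A$. It is a proper analytic subset of $\hX$, so $\hU$ is connected.

\begin{proposition}
\label{proposition:closure}
Let $G$ be the closure of $A$ in $\Aut(\hU)$. Then $G$ is a Lie group
acting smoothly and properly on $\hU$, the subgroup $\Gamma$ is a lattice
in $G$, and $U$ is Zariski open in $X$.
\end{proposition}

\begin{proof}
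Let ${\cal S}=\{a^*s_i:a\in A,\ 0\leq i\leq N\}$. Since $\Psi_{\hX}$ is
$A$-invariant, we have
\begin{equation}
\label{eq:bound}
\mu:=\sup_{s\in{\cal S}}|s|^{2/m}\leq C\Psi_{\hX}.
\end{equation}
So $\cal S$ is a locally bounded family, and its members and their
derivatives are equicontinuous. It follows that $\mu$ is a continuous,
positive, $A$-invariant volume form on $\hU$, of finite total mass on $U$.

For $\xi\in T_x\hU$ put
$$\|\xi\|=\frac{\sup_{s,s'\in{\cal S}}|s(x)\,ds'(\xi)-s'(x)\,ds(\xi)|}
{\sup_{s\in{\cal S}}|s(x)|^2},$$
computed in any local trivialization of the $m$-canonical bundle. This is
a continuous $A$-invariant family of seminorms. It is a norm on $\hU_0$,
because the $s_i/s_0$ give an immersion there. Hence it is a norm on all
of $\hU$. So $A$ preserves a path metric which induces the topology of
$\hU$.

By the theorem of van Dantzig and van der Waerden (see
\cite[I.4]{KN}), the isometry group of a connected, locally compact
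metric space is locally compact and acts properly. Limits of holomorphic
maps are holomorphic, so $G$ is a closed subgroup of this isometry group.
By Bochner--Montgomery \cite{BM}, $G$ is a Lie group acting smoothly. By
continuity $G$ preserves $\mu$.

Let $dg$ be a left Haar measure, and let $\beta\geq0$ be a nonzero,
continuous, compactly supported function on $\hU$. The function
$\beta^\sharp(x)=\int_G\beta(g^{-1}x)\,dg$ is continuous and
$G$-invariant, and vanishes off $G\cdot{\rm supp}(\beta)$. So it is
bounded. Integrating $\beta(g^{-1}x)$ over $\Gamma\bs(G\times\hU)$ in two
ways gives
$$\vol(\Gamma\bs G)\int_{\hU}\beta\,\mu=\int_U\beta^\sharp\mu<\infty.$$
Hence $\Gamma$ is a lattice, and in particular $G$ is unimodular.

Finally, for $g\in G$ the form $g^*s_0$ is a limit of forms $a^*s_0$ with
$a\in A$. By (\ref{eq:bound}) and Montel's theorem, it extends to a form
on $\hX$ which vanishes off $\hU$. Consider the local weights
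$$\varphi=\log\int_{\Gamma\bs G}|g^*s_0|^2\,dg.$$
They are plurisubharmonic, and they define a singular metric on $mK_X$.
By (\ref{eq:bound}) this extends to a singular metric on $m(K_{\oX}+B)$
with plurisubharmonic weights. At points of $U$ the weight is finite, so
its Lelong number is zero. Near a point $z\in X\setminus U$ we have
$\varphi(x)\leq\log|x-z|^2+O(1)$. Thus $X\setminus U$ is the intersection
of $X$ with an upper level set of the Lelong numbers on $\oX$. By Siu's
theorem \cite{Si} that level set is analytic in $\oX$, hence algebraic.
\end{proof}

In particular $U$ is a variety of log general type, so Proposition
\ref{proposition:bounded} applies to the cover $\hU\to U$.

\subsection{Semisimplicity}

Let $H$ be the identity component of $G$, with Lie algebra $\fh$. Since
$H$ is open in $G$, the group $\Gamma\cap H$ is a lattice in $H$.

\begin{proposition}
\label{proposition:semisimple}
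The group $H$ is semisimple with no compact factors.
\end{proposition}

\noindent
{\bf Compact factors. } Let $M$ be the largest compact, connected,
semisimple normal subgroup of $H$. It is normal in $G$. We claim that $M$
is trivial.

Let $E$ be the space of $\Gamma$-invariant holomorphic $m$-canonical forms
$s$ on $\hU$ with $|s|^{2/m}=O(\mu)$. Such forms are bounded forms on $U$,
so $E$ is finite-dimensional. It contains the $s_i$.

For each number $\lambda$, only finitely many irreducible representations
of $M$ have Casimir eigenvalue $\lambda$ (for the Killing form), and every
automorphism of $M$ permutes them. The projection $\Pi_\lambda$ onto the
sum of the corresponding isotypic components is given by integration
against a continuous function on $M$ which is invariant under all
automorphisms. So $\Pi_\lambda$ commutes with $\Gamma$. Since $M$
preserves $\mu$, it follows that $\Pi_\lambda$ preserves $E$. As
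$\dim E<\infty$, only finitely many $\Pi_\lambda$ are nonzero on $E$. By
the Peter--Weyl theorem, the $M$-translates of each $s_i$ therefore span a
finite-dimensional space.

Suppose that $\phi_t$ is a nontrivial one-parameter subgroup of $M$, and
let $x\in\hU_0$. By the previous paragraph, $(\phi_t^*s_i)(x)$ is a finite
sum of exponentials in $t$. So it extends to an entire function
$P_i(\zeta)$, with $P_0(0)\neq0$. The flow $\phi_t$ comes from a
holomorphic vector field. Since it is complete in real time, the complex
orbit $\phi_\zeta(x)$ is defined on a maximal strip $b_-<\im\zeta<b_+$. By
analytic continuation $(\phi_\zeta^*s_i)(x)=P_i(\zeta)$ on this strip.
Thus, wherever $P_0(\zeta)\neq0$, we have $\phi_\zeta(x)\in\hU_0$ and
$$(s_i/s_0)(\phi_\zeta(x))=P_i(\zeta)/P_0(\zeta).$$

Suppose $b_+<\infty$, and choose $t\in\R$ with $P_0(t+\sqrt{-1}\,b_+)\neq0$.
Since $U_0$ is closed in $\C^N$, the image in $U$ of the path
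$\tau\mapsto\phi_{t+\sqrt{-1}\tau}(x)$ converges to a point of $U_0$ as
$\tau\to b_+$. As $\hU\to U$ is a covering, the path itself converges in
$\hU$. So the orbit can be continued, contradicting the maximality of the
strip. Hence $b_+=\infty$, and similarly $b_-=-\infty$.

Now flow out a small polydisk $\Delta^{n-1}\subset\hU_0$ transverse to the
vector field. This gives a holomorphic map $\C\times\Delta^{n-1}\to\hX$
which pulls back $s_0$ to a nonzero bounded form. That is impossible,
since $\Psi=0$ on $\C\times\Delta^{n-1}$. The claim is proved.

\bigskip
\noindent
{\bf The radical. } If $H$ is not semisimple, then its nilradical $R$ is
nontrivial. We will construct finite extensions of $\Gamma$ in $G$ of
unbounded index, contradicting Proposition \ref{proposition:bounded}.

The connected nilpotent group $R$ has a unique maximal compact subgroup
$T$. It is a torus, and it is normal in $G$. If $T\neq1$, let $T[k]$ be its
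$k$-torsion subgroup. Since $\Gamma\cap T$ is finite, the groups
$\Gamma\cdot T[k]$ are the required extensions.

So assume that $R$ is simply connected. A theorem of Mostow
\cite[Lemma 3.9]{Mos} (see also \cite{Ge}) states that, in a connected Lie
group with no nontrivial compact connected semisimple normal subgroup,
every lattice meets the nilradical in a lattice. So $\Gamma\cap R$ is a
lattice in $R$. Then $V=\Gamma\cap Z(R)$ is a lattice in the center
$Z(R)\cong\R^r$, where $r\geq1$ (see \cite[Ch.~II]{Ra}). The group $\Gamma$
normalizes $\frac1kV$, and has index $k^r$ in $\Gamma\cdot\frac1kV$. This
proves Proposition \ref{proposition:semisimple}. \qed

\bigskip

If $H$ is trivial, then $G$ is discrete and $[A:\Gamma]<\infty$, so Theorem
\ref{theorem:splitting} holds with $D$ a point. Assume from now on that
$H\neq1$. Let $L=\Ad(H)$ and let $D=L/K$ be its symmetric space. The group
$G$ acts isometrically on $D$ through
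$$\rho=\Ad:G\to\Aut(\fh).$$

Put $\Gamma_0=\Gamma\cap H$. We use the following consequences of the Borel
density theorem \cite[Ch.~V]{Ra}. The group $\rho(\Gamma_0)$ is a Zariski
dense lattice in $L$, its normalizer in $\Aut(\fh)$ is discrete, and
$\Gamma\cap Z(H)$ has finite index in $Z(H)$. In particular $\rho(\Gamma)$
is discrete. By Selberg's lemma we may replace $\Gamma$ by a finite index
subgroup so that
$$\Lambda:=\rho(\Gamma)\mbox{\ is a torsion-free lattice in\ }L.$$
This replaces $X$ and $U$ by finite covers. It does not change $\hX$,
$\hU$, $G$ or the forms $s_i$ on $\hX$. We write
$\Gamma_1=\Gamma\cap\ker\rho$. This group centralizes $H$.

\subsection{The harmonic map}

A map $f$ from a complex manifold to $D$ is {\em pluriharmonic} if it is
harmonic on every complex curve. Such a map is harmonic for every K\"ahler
metric. It stays pluriharmonic after composition with a biholomorphism of
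the source or an isometry of $D$. We identify $T_yD$ with the subspace
$\fp_y\subset\fh$ in the Cartan decomposition at $y$.

Fix a normal crossing compactification $\overline{U}$ of $U$, and a
Poincar\'e-type metric $\omega_P$ on $U$. We will use the following
results.

\begin{itemize}
\item (Jost--Zuo \cite{JZ}, Mochizuki \cite{TM1}, \cite[Ch.~25]{TM2}) Let
$\pi_1(U)\to L$ have Zariski dense image. Suppose that the loop around each
component of $\overline{U}\setminus U$ acts on $\fh$ with all eigenvalues
of modulus $1$. Then there is an equivariant pluriharmonic map from the
universal cover of $U$ to $D$ which is Lipschitz for
$\omega_P$.\footnote{In the language of \cite{TM2}, the semisimple flat
bundle $\fh\otimes\C$ has a tame, purely imaginary pluriharmonic metric.
The condition on eigenvalues says that the residues of its Higgs field are
nilpotent, so the Higgs field is bounded for $\omega_P$ by \cite{TM1}. The
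metric is a map $f_0$ to $\GL_d(\C)/{\rm U}(d)$, in which $D$ is totally
geodesic. The distance from $f_0$ to $D$ is a plurisubharmonic function on
$U$ of $\log\log$ growth, so it is constant. The computation which ends the
proof of Proposition \ref{proposition:equivariant} then shows that the
projection of $f_0$ to $D$ is a translate of $f_0$ by a fixed isometry.}

\item (Sampson \cite{Sam}) If $f$ is pluriharmonic, then
$d^\nabla\partial f=0$, and $df(T^{1,0}_x)$ is an abelian subspace of
$\fp_{f(x)}\otimes\C$.

\item (Carlson--Toledo \cite[\S4]{CT}) Suppose that $L$ is simple and is not
$\PSL_2(\R)$. If $W\subset\fp\otimes\C$ is an abelian subspace with
$\dim_{\C}W\geq\frac12\dim_{\R}\fp$, then $D$ is Hermitian, and
$W=\fp^{1,0}$ for one of its two invariant complex structures.
\end{itemize}

We first check the condition on eigenvalues.

\begin{lemma}
\label{lemma:loops}
Let $\gamma\in\Gamma$ be the class of a loop around a component of
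$\overline{U}\setminus U$. Then every eigenvalue of $\rho(\gamma)$ has
modulus $1$.
\end{lemma}

\begin{proof}
A punctured polydisk $\Delta^*\times\Delta^{n-1}\subset U$ lifts to a local
biholomorphism $\Phi:\HH\times\Delta^{n-1}\to\hU$ with
$\Phi(z+1,w)=\gamma\Phi(z,w)$. Suppose that the lemma fails. Since
$\det\rho(\gamma)=1$, there is a nonzero $\xi\in\fh$ such that
$\rho(\gamma)^{-k}\xi\to0$ exponentially as $k\to+\infty$.

Fix $i$ and $w$. For $g\in G$, let $F_g(z)$ be the coefficient at $(z,w)$ of
the form $(g\Phi)^*s_i$. This is a bounded form on $\HH\times\Delta^{n-1}$,
so the function $F_g$ is bounded on $\{\im z\geq1\}$. As $s_i$ is
$\Gamma$-invariant,
$$F_g(z+k)=F_{\gamma^{-k}g\gamma^k}(z)\qquad(k\in\Z).$$
Take $g=\exp(t\xi)$. Then $\gamma^{-k}g\gamma^k\to1$ exponentially. The
action of $G$ is smooth, so $(F_g-F_1)(x+\sqrt{-1})$ decays exponentially as
$x\to+\infty$. Therefore
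$$\int_{\R}\frac{\log|(F_g-F_1)(x+\sqrt{-1})|}{1+x^2}\,dx=-\infty.$$
This integral is finite for every nonzero bounded holomorphic function on a
half-plane, so $F_g=F_1$.

Thus $\exp(t\xi)$ preserves each $s_i$. The functions $s_i/s_0$ immerse
$\hU_0$, so $\xi=0$. This is a contradiction.
\end{proof}

We obtain a $\Gamma$-equivariant pluriharmonic map $f:\hU\to D$ which is
Lipschitz for $\omega_P$. The next proposition is the central step, in which
uniqueness gives invariance.

\begin{proposition}
\label{proposition:equivariant}
The map $f$ is $G$-equivariant.
\end{proposition}

\begin{proof}
Define
$$\omega=dd^c\log\int_{\Gamma\bs G}\sum_i|g^*s_i|^2\,dg.$$
By (\ref{eq:bound}), this is the pullback of the Fubini--Study form by a
holomorphic map from $\hU$ to the projective space of
$L^2(\Gamma\bs G)^{N+1}$. That map is an immersion, because for each
$x\in\hU$ the set of $g$ with $gx\in\hU_0$ is open and nonempty. So $\omega$
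is a $G$-invariant K\"ahler form on $\hU$. By (\ref{eq:bound}) again, the
induced form on $U$ extends to a closed positive current on $\overline{U}$.

A product of closed positive $(1,1)$-currents on a compact K\"ahler manifold
has finite mass on an open set where they are all smooth
\cite[Proposition 1.6]{BEGZ}. Hence
$$\int_U\omega_P\wedge\omega^{n-1}<\infty.$$
For the rest of the proof, norms and integrals refer to $\omega$. Since $f$
is Lipschitz for $\omega_P$, we get $\int_U|df|^2<\infty$. Since $\omega_P$
is complete, there are compactly supported functions $0\leq\chi_j\leq1$ on
$U$ which tend to $1$ pointwise, and whose $\omega_P$-Lipschitz constants
tend to $0$. These satisfy $\int_U|d\chi_j|^2\to0$.

Now consider
$$u(g,x)=d_D\big(f(x),\rho(g)^{-1}f(gx)\big).$$
For fixed $g$ this is the distance between two harmonic maps, so it is
subharmonic and locally Lipschitz in $x$. Its gradient in $x$ satisfies
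$$|\nabla u|(g,x)\leq|df|(x)+|df|(gx).$$
The function $u$ is invariant under the two actions
$(g,x)\mapsto(\gamma g,x)$ and $(g,x)\mapsto(g\gamma^{-1},\gamma x)$ of
$\Gamma$. So it descends to the quotient $\cal M$ of $G\times\hU$ by both
actions, which is a flat bundle over $U$ with fiber $\Gamma\bs G$. The
involution $(g,x)\mapsto(g^{-1},gx)$ preserves the measure and exchanges the
two actions. Therefore
$$\int_{\cal M}|df|^2(gx)=\int_{\cal M}|df|^2(x)
=\vol(\Gamma\bs G)\int_U|df|^2,$$
and so $\nabla u\in L^2({\cal M})$.

Fix $b>0$, and test the subharmonicity of $u$ against $\chi_j\min(u,b)$.
(Use a partition of unity on $U$ which trivializes $\cal M$, integrate by
parts for each $g$, and then integrate over $\Gamma\bs G$.) This gives
$$\int_{\{u<b\}}\chi_j|\nabla u|^2\leq
b\,\|d\chi_j\|_{L^2({\cal M})}\|\nabla u\|_{L^2({\cal M})}.$$
Letting $j\to\infty$ and then $b\to\infty$, we find that $\nabla u=0$ almost
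everywhere. By continuity, $u(g,\cdot)$ is constant for every $g$.

It remains to see that the constant is zero. This is the classical
uniqueness argument for harmonic maps (see \cite{SY}). Write
$$\rho(g)^{-1}f(gx)=\exp(v(x))f(x),\qquad v(x)\in\fp_{f(x)}.$$
A tangent vector $\eta$ at $x$ gives a Jacobi field $J$ along the geodesic
$c(t)=\exp(tv(x))f(x)$, with $J(0)=df(\eta)$ and $J'(0)=\nabla_\eta v$. The
Laplacian of $u(g,\cdot)^2$ is the sum, over an orthonormal basis of vectors
$\eta$, of
$$2\int_0^1\big(|J'|^2+|[J,\dot c]|^2\big)\,dt.$$
This Laplacian is zero, so $\nabla v=0$ and $[df,v]=0$. The derivative of
$v$, viewed as an $\fh$-valued function, is $\nabla v+[df,v]$. Hence $v$ is
a constant element of $\bigcap_x\fp_{f(x)}$. This subspace is
$\Lambda$-invariant, so it is an ideal of $\fh$ by Borel density. An ideal
contained in $\fp$ is abelian, and so is zero. Thus $v=0$.
\end{proof}

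Since $H$ is transitive on $D$, it follows that $f$ restricts to a
submersion on each $H$-orbit.

\begin{lemma}
\label{lemma:holomorphic}
The space $D$ is Hermitian, and $f$ is holomorphic for some invariant
complex structure on $D$.
\end{lemma}

\begin{proof}
We treat each irreducible factor of $D$ separately, keeping the same
notation. Since $f$ is a submersion, the abelian subspace
$W=df(T_x^{1,0})$ satisfies $W+\overline{W}=\fp\otimes\C$. It suffices to
show that $W$ is $\fp^{1,0}$ or $\fp^{0,1}$ at each point, since $\hU$ is
connected. If the factor is not the hyperbolic plane, this is the theorem of
Carlson--Toledo.

For the hyperbolic plane, $W$ is a line, and we must show that it is
isotropic for the complexified metric. Suppose that it is not isotropic at
some point. Nearby we can write $\partial f=\alpha\otimes w$, with $\alpha$ a
$(1,0)$-form and $\langle w,w\rangle=1$. Pairing the equation
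$d^\nabla\partial f=0$ with $w$ gives $d\alpha=0$. The tensor
$\alpha^2=\langle\partial f,\partial f\rangle$ is $H$-invariant, so the Lie
derivative of $\alpha$ along each $\xi\in\fh$ vanishes. By Cartan's formula
each $\alpha(\xi)$ is locally constant, and therefore
$\alpha([\xi,\xi'])=\xi(\alpha(\xi'))=0$. As $\fh=[\fh,\fh]$, the form
$\alpha$ vanishes along the $H$-orbits. Then so does $df$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:splitting}}
\label{subsection:splitting}

Since $D$ is a bounded domain, $f$ extends to a holomorphic map
$f:\hX\to D$. This extension is $A$-equivariant. It descends to a
holomorphic map
$$\phi:X\to S:=\Lambda\bs D.$$
The quotient $S$ is a quasi-projective variety, and every holomorphic map
from a variety to $S$ is a morphism. For arithmetic lattices this is due to
Baily--Borel \cite{BB} and Borel \cite{Bo}. For the remaining irreducible
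factors, which are ball quotients by \cite{Ma}, see \cite{Mok} and
\cite{De}. So $\phi$ is a morphism.

\bigskip
\noindent
{\bf Splitting $U$. } Choose $o\in D$ lying over a general point of $S$. Put
$\hF=f^{-1}(o)\cap\hU$, and let $K'$ be the stabilizer of $o$ in $H$. The
group $K'$ is connected and contains $Z(H)$. By Proposition
\ref{proposition:equivariant} we have $\hU=H\times_{K'}\hF$, so $\hF$ is
connected. The fiber of $U\to S$ below $o$ is $F=\Gamma_1\bs\hF$, and it is
of log general type.

Since $K'$ commutes with $\Gamma_1$, it acts holomorphically on $F$. It acts
through the compact connected group $K'/(\Gamma\cap Z(H))$. A nontrivial
compact connected Lie group has arbitrarily large finite subgroups. So, by
Proposition \ref{proposition:bounded} applied to the trivial cover of $F$,
this action is trivial. Being connected, $K'$ then acts trivially on $\hF$.
In particular $Z(H)$ acts trivially on $\hU$, so $H=L$.

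We now have a diffeomorphism
$$D\times\hF\to\hU,\qquad(h\cdot o,y)\mapsto hy.$$
It is holomorphic in $y$. The tangent space to the orbit $Hy$ at $y\in\hF$
is the sum of the nontrivial isotypic components of $K'$ in $T_y\hU$, so it
is a complex subspace. Thus $Hy$ is a complex submanifold, which $f$ maps
biholomorphically onto $D$. So the diffeomorphism is holomorphic in the
first variable as well.

The group $\Gamma_0\subset H$ acts on the first factor, and $\Gamma_1$ acts
on the second. Since $\rho(\Gamma_0)$ has finite index in $\Lambda$, the
product $\Gamma_0\times\Gamma_1$ has finite index in $\Gamma$. We replace
$\Gamma$ by this subgroup. Then $S=\Gamma_0\bs D$ and $U\cong S\times F$.
This isomorphism is algebraic by Lemma \ref{lemma:algebraic}.

\bigskip
\noindent
{\bf Splitting $X$. } So far $H$ is only known to act on $\hU$. However, its
subgroup $A_0=A\cap H$ acts on $\hX$, and $A_0$ is dense in $H$ because $H$
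is open in $G$.

Write $X_s=\phi^{-1}(s)$, and let $Y$ be the fiber below $o$. Since $o$ is
general, $Y$ is smooth and of log general type, and contains $F$ as a dense
open subset. Let $\Sigma\subset S$ be the image of $A_0\cdot o$, which is a
dense set. The elements of $A_0$ commute with $\Gamma_1$. So for every
$s\in\Sigma$ they give a biholomorphism $Y\to X_s$ which extends the identity
map of $F$.

Let $Z\subset X\times Y$ be the Zariski closure of the graph of the
projection $U\to F$. The two maps
$$Z\to X,\qquad Z\to S\times Y$$
are birational morphisms over $S$. The complement of the graph in $Z$ has
dimension less than $n$. Hence, for general $s$, the fiber $Z_s$ is the
closure of the diagonal of $F$ in $X_s\times Y$. If in addition
$s\in\Sigma$, this closure is the graph of a biholomorphism, and both
morphisms are bijective over $s$.

The set of $s$ over which both morphisms are bijective is constructible, and
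we have just seen that it is Zariski dense. So it contains a nonempty Zariski
open set $S'$. By Zariski's Main Theorem both morphisms are isomorphisms over
$S'$.

Let $D'\subset D$ be the preimage of $S'$. We have shown that the isomorphism
$D\times F\to\Gamma_1\bs\hU$ extends over $D'$ to a biholomorphism
$D'\times Y\to\Gamma_1\bs f^{-1}(D')$. The isomorphism commutes with $A_0$,
which acts on both $D\times Y$ and $\Gamma_1\bs\hX$. So it extends in the same
way over every $A_0$-translate of $D'$. These translates cover $D$, and
therefore
$$\Gamma_1\bs\hX\cong D\times Y.$$
It follows that $X\cong S\times Y$, algebraically by Lemma
\ref{lemma:algebraic}, and that $\hX\cong D\times\hY$ for a regular cover
$\hY$ of $Y$ with deck group $\Gamma_1$. This proves (1) and (2).

We now know that $H=\Aut^0(D)$ acts on $\hX$, so $A=G$. The open subgroup
$H\times\Gamma_1$ of $G$ contains a lattice, and so has finite index. This
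proves (3). \qed

\subsection{Bounded domains and arithmetic varieties}

\noindent
{\bf Proof of Corollary \ref{corollary:domain}: } It suffices to show that
$X=\Gamma\bs\Omega$ is of log general type. Let
$$v=\sup_h h^*\Psi_{\Delta^n}$$
be the Carath\'eodory volume form, where $h$ ranges over holomorphic maps
$\Omega\to\Delta^n$. It is $\Gamma$-invariant and satisfies
$v\leq\Psi_\Omega$. It is positive because $\Omega$ is bounded.

Near a point $x$ we may normalize $h(x)=0$, which gives a compact family of
maps. So $v$ is continuous, and near $x$ only maps whose Jacobian at $x$ is
bounded away from zero contribute to the supremum. For these maps the forms
$dd^c\log h^*\Psi_{\Delta^n}$, which are pullbacks of the Poincar\'e metric,
are uniformly positive near $x$. Hence $\log v$ is strictly plurisubharmonic.

Since $v\leq\Psi_X$, it defines a singular metric on $K_{\oX}+B$ whose
curvature is a positive current, strictly positive on $X$. A line bundle with
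such a metric is big \cite[Theorem 1.2]{Bou}. \qed

\bigskip
\noindent
{\bf Proof of Theorem \ref{theorem:arithmetic}: } Take $\hX=\tX$ and
$\Gamma=\pi_1(X)$, and let $\Comm_A(\Gamma)$ be the commensurator of $\Gamma$
in $A=\Aut(\tX)$. By Lemma \ref{lemma:algebraic}, the hidden symmetries of $X$
correspond to the double cosets of $\Gamma$ in $\Comm_A(\Gamma)$. Each double
coset is a finite union of cosets. So there are infinitely many hidden
symmetries exactly when $[\Comm_A(\Gamma):\Gamma]=\infty$.

By Theorem \ref{theorem:splitting}, the group
$\Comm_L(\Gamma_0)\times\Gamma_1$ has finite index in $\Comm_A(\Gamma)$, where
$L=\Aut^0(D)$. After passing to a finite index subgroup, $\Gamma_0$ is a
product of irreducible lattices $\Lambda_i$ in factors $L_i$ of $L$, and
$\Comm_L(\Gamma_0)$ is the product of their commensurators. By theorems of
Borel and Margulis (see \cite[Ch.~IX]{Ma}), $\Comm_{L_i}(\Lambda_i)$ is dense
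in $L_i$ if $\Lambda_i$ is arithmetic, and contains $\Lambda_i$ with finite
index otherwise.

So if $X$ has infinitely many hidden symmetries, then some $\Lambda_i$ is
arithmetic. Conversely, the commensurator of an arithmetic direct factor of a
finite cover lies in $\Comm_A(\Gamma)$. This proves (1).

Write the finite cover as $S_1\times S_2\times Y$, where $S_1$ collects the
arithmetic factors and $S_2$ the others. The closure of any orbit in this
cover is a finite union of slices $S_1\times\{{\rm pt}\}$. An orbit is
therefore Zariski dense exactly when $S_2\times Y$ is a point, that is, when
$\tX=D$ and $\Gamma$ is arithmetic. This proves (2). \qed

\section{Examples}

\subsection{Twisted products and blow-ups}

The passage to a finite index subgroup in Theorem \ref{theorem:splitting} is
needed. Let $C$ be a compact hyperbolic curve with a free involution, and let
$Y$ be the Fermat quintic surface with the involution which exchanges two
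coordinates. Let $X$ be the quotient of $C\times Y$ by the diagonal
involution. Then $\tX=\Delta\times Y$, but $\pi_1(X)$ is a surface group which
acts nontrivially on both factors.

Hidden symmetries are not determined by the fundamental group or by the
birational type. Let $X$ be the blow-up at one point of a compact arithmetic
quotient of the $2$-ball. Every finite cover of $X$ contains a $(-1)$-curve,
and so is neither locally symmetric nor a product of curves. By Corollary
\ref{corollary:gap}, $X$ has at most $c_2\vol(X)$ hidden symmetries, although
$\pi_1(X)$ is arithmetic.

\subsection{A near counterexample}

The hypothesis of log general type cannot be weakened to log Kodaira dimension
$n-1$. Let $\Lambda<\SL_2(\Z)$ be a principal congruence subgroup of level at
least $3$, and let
$$X=(\Lambda\ltimes\Z^2)\bs(\HH\times\C)$$
be the universal elliptic curve over $\Lambda\bs\HH$. This surface has log
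Kodaira dimension $1$. The group $\SL_2(\Q)\ltimes\Q^2$ acts on $\HH\times\C$
and commensurates $\pi_1(X)$, so every point of $X$ has a dense orbit.

Yet no finite cover of $X$ has a locally symmetric direct factor of positive
dimension. Such a factor would receive only constant maps from the elliptic
curves which fill out the cover. These curves would then all be isomorphic to
the complementary factor, whereas their moduli vary. The proof above breaks
down at the start, since $\Psi_X=0$.

This example suggests the following.

\begin{question}[Mixed case]
Let $X$ be a variety of nonnegative log Kodaira dimension in which some point
has a Zariski dense orbit. After passing to a finite cover, is the base of the
logarithmic Iitaka fibration of $X$ birational to an arithmetic variety?
\end{question}

\begin{thebibliography}{ABCDEF}
\small

\bibitem[BB]{BB}
W.L. Baily and A. Borel, Compactification of arithmetic quotients of bounded
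symmetric domains, {\em Annals of Math.} 84 (1966), 442--528.

\bibitem[BM]{BM}
S. Bochner and D. Montgomery, Locally compact groups of differentiable
transformations, {\em Annals of Math.} 47 (1946), 639--653.

\bibitem[Bo]{Bo}
A. Borel, Some metric properties of arithmetic quotients of symmetric spaces
and an extension theorem, {\em J. Diff. Geom.} 6 (1972), 543--560.

\bibitem[Bou]{Bou}
S. Boucksom, On the volume of a line bundle, {\em Internat. J. Math.} 13
(2002), 1043--1063.

\bibitem[BEGZ]{BEGZ}
S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, Monge--Amp\`ere equations
in big cohomology classes, {\em Acta Math.} 205 (2010), 199--262.

\bibitem[CG]{CG}
J. Carlson and P. Griffiths, A defect relation for equidimensional holomorphic
mappings between algebraic varieties, {\em Annals of Math.} 95 (1972),
557--584.

\bibitem[CT]{CT}
J. Carlson and D. Toledo, Harmonic mappings of K\"ahler manifolds to locally
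symmetric spaces, {\em Publ. Math. IH\'ES} 69 (1989), 173--201.

\bibitem[De]{De}
Y. Deng, Big Picard theorems and algebraic hyperbolicity for varieties
admitting a variation of Hodge structures, {\em \'Epijournal G\'eom.
Alg\'ebrique} 7 (2023).

\bibitem[FW1]{FW1}
B. Farb and S. Weinberger, Hidden symmetries and arithmetic manifolds, in
{\em Geometry, spectral theory, groups, and dynamics}, Contemp. Math. 387
(2005), 111--119.

\bibitem[FW2]{FW2}
B. Farb and S. Weinberger, Isometries, rigidity and universal covers,
{\em Annals of Math.} 168 (2008), 915--940.

\bibitem[Fr]{Fr}
S. Frankel, Locally symmetric and rigid factors for complex manifolds via
harmonic maps, {\em Annals of Math.} 141 (1995), 285--300.

\bibitem[Ge]{Ge}
A. Geng, When are radicals of Lie groups lattice-hereditary?, {\em New York J.
Math.} 21 (2015), 321--331.

\bibitem[HMX]{HMX}
C. Hacon, J. McKernan and C. Xu, ACC for log canonical thresholds,
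{\em Annals of Math.} 180 (2014), 523--571.

\bibitem[Ii]{Ii}
S. Iitaka, {\em Algebraic geometry}, Graduate Texts in Math. 76,
Springer-Verlag, 1982.

\bibitem[JZ]{JZ}
J. Jost and K. Zuo, Harmonic maps of infinite energy and rigidity results for
Archimedean and non-Archimedean representations of fundamental groups of
quasiprojective varieties, {\em J. Diff. Geom.} 47 (1997), 469--503.

\bibitem[Ka]{Ka}
D. Kazhdan, On arithmetic varieties II, {\em Israel J. Math.} 44 (1983),
139--159.

\bibitem[Ko]{Ko}
S. Kobayashi, {\em Hyperbolic complex spaces}, Grundlehren 318,
Springer-Verlag, 1998.

\bibitem[KN]{KN}
S. Kobayashi and K. Nomizu, {\em Foundations of differential geometry},
Vol.~I, Interscience, 1963.

\bibitem[Kr]{Kr}
R. Krishnamoorthy, Correspondences without a core, {\em Algebra Number Theory}
12 (2018), 1173--1214.

\bibitem[LW]{LW}
K. Liu and Y. Wu, Geometry of complex bounded domains with finite-volume
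quotients, preprint, 2018.

\bibitem[Ma]{Ma}
G.A. Margulis, {\em Discrete subgroups of semisimple Lie groups},
Springer-Verlag, 1991.

\bibitem[SM]{SM}
S. Mochizuki, Correspondences on hyperbolic curves, {\em J. Pure Appl.
Algebra} 131 (1998), 227--244.

\bibitem[TM1]{TM1}
T. Mochizuki, Asymptotic behaviour of tame nilpotent harmonic bundles with
trivial parabolic structure, {\em J. Diff. Geom.} 62 (2002), 351--559.

\bibitem[TM2]{TM2}
T. Mochizuki, Asymptotic behaviour of tame harmonic bundles and an application
to pure twistor $D$-modules I, II, {\em Mem. Amer. Math. Soc.} 185 (2007),
nos. 869, 870.

\bibitem[Mok]{Mok}
N. Mok, Projective algebraicity of minimal compactifications of
complex-hyperbolic space forms of finite volume, in {\em Perspectives in
analysis, geometry, and topology}, Progr. Math. 296 (2012), 331--354.

\bibitem[Mos]{Mos}
G.D. Mostow, Arithmetic subgroups of groups with radical, {\em Annals of
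Math.} 93 (1971), 409--438.

\bibitem[Na]{Na}
A. Nadel, Semisimplicity of the group of biholomorphisms of the universal
covering of a compact complex manifold with ample canonical bundle,
{\em Annals of Math.} 132 (1990), 193--211.

\bibitem[PS]{PS}
I.I. Piatetski-Shapiro and I.R. Shafarevich, Galois theory of transcendental
extensions and uniformization, {\em Izv. Akad. Nauk SSSR Ser. Mat.} 30 (1966),
671--704.

\bibitem[Ra]{Ra}
M.S. Raghunathan, {\em Discrete subgroups of Lie groups}, Springer-Verlag,
1972.

\bibitem[Sa]{Sa}
F. Sakai, Kodaira dimensions of complements of divisors, in {\em Complex
analysis and algebraic geometry}, Iwanami Shoten, 1977, 239--257.

\bibitem[Sam]{Sam}
J.H. Sampson, Applications of harmonic maps to K\"ahler geometry, Contemp.
Math. 49 (1986), 125--134.

\bibitem[SY]{SY}
R. Schoen and S.T. Yau, Compact group actions and the topology of manifolds
with nonpositive curvature, {\em Topology} 18 (1979), 361--380.

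\bibitem[Si]{Si}
Y.T. Siu, Analyticity of sets associated to Lelong numbers and the extension
of closed positive currents, {\em Invent. Math.} 27 (1974), 53--156.

\end{thebibliography}
\end{document}
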